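\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Nn}{\mathrm{N}\mathfrak{n}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
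\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{c\operatorname{-Ind}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Automorphic representations with small field of rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a connected reductive group over a number field, with root system $\Phi$. We show that the cohomological cusp forms on $\bG$ of principal level $\fn$ whose field of rationality has bounded degree number $O(\Nn^{|\Phi|+\epsilon})$. This gives, for every sequence of levels, the power saving asked for by Shin and Templier.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a connected reductive $k$-group $\bG\neq1$, and write $\Phi$ for its absolute root system. The \textit{field of rationality} $\Q(\pi)$ of an automorphic representation $\pi=\pi_\infty\otimes\pi_f$ is the subfield of $\C$ fixed by those automorphisms of $\C$ which preserve the isomorphism class of $\pi_f$. Let $\xi$ be an irreducible algebraic representation of $\operatorname{Res}_{k/\Q}\bG$ over $\C$, and let $K(\fn)$ be the principal congruence subgroup attached to an ideal $\fn$. Following \cite{ST14}, let $\cF(\fn)$ be the family of $\xi$-cohomological cuspidal representations in which $\pi$ is counted $m(\pi)\dim\pi_f^{K(\fn)}$ times, $m(\pi)$ being its multiplicity in the cusp forms. Let $\cF^{\le A}(\fn)$ be the subfamily on which $[\Q(\pi):\Q]\le A$.

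In \cite{Ser97}, Serre showed that forms with a Hecke field of bounded degree have density zero in $S_w(\Gamma_0(N))$ as $N\to\infty$, provided $N$ stays prime to an auxiliary prime. In \cite[Theorem 1.7]{ST14}, Shin and Templier proved that $|\cF^{\le A}(\fn)|/|\cF(\fn)|\to0$ for quasi-split classical groups and for unitary groups, provided some fixed prime is either coprime to $\fn$ or divides it to a power tending to infinity. In the first case they save a power of $\log|\cF(\fn)|$. Binder removed the condition on the level for $\GL_2$ \cite{Bin17} and for unitary groups \cite{Bin19}, without a rate of decay. See \cite{SS24} for related results on Hilbert and Siegel forms.

In \cite[Sec. 1.4]{ST14}, Shin and Templier ask whether the condition on the level can be dropped, and whether $|\cF^{\le A}(\fn)|=O(|\cF(\fn)|^{\delta})$ with $\delta<1$ for an arbitrary reductive group. They obtain such a bound for general linear and classical groups when the levels are supported on a fixed finite set of primes. With no hypothesis on $\bG$, $\xi$ or $\fn$, we show that:

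\begin{thm*}
For all $A\ge1$ and $\epsilon>0$,
\[
|\cF^{\le A}(\fn)|\ll_{A,\epsilon}\dim\xi\cdot\Nn^{|\Phi|+\epsilon}.
\]
\end{thm*}

In the setting of \cite{ST14}, where $\bG$ has discrete series and $\xi$ is regular, $\cF(\fn)$ has $\Nn^{\dim\bG+o(1)}$ members. We therefore obtain (Corollary \ref{cor:power})
\[
|\cF^{\le A}(\fn)|\ll|\cF(\fn)|^{\delta+\epsilon},\qquad\delta=\frac{|\Phi|}{\dim\bG}<1,
\]
which answers both questions. We can also let $A$ grow: at prime power level, almost every member of the family has degree at least a fixed power of $\Nn$ (Corollary \ref{cor:growth}). These results concern principal levels, with the weights above. They do not give a power saving in Serre's original family $\Gamma_0(N)$; see Remark \ref{rem:sharp}.

The local argument is adapted from Mishra \cite{Mis15}. To determine the Bernstein center of a tame supercuspidal block, he computes the stabilizer of a supercuspidal representation in the group of unramified characters. He moves the twist onto Yu's datum, uses the theorem of Hakim and Murnaghan to decide when the twisted datum is equivalent to the original one, and is left with a question in depth zero. We do the same with $\Aut(\C)$ in place of the unramified characters. A Galois twist raises the positive depth part of the datum to a power. So when the residue characteristic is large, a large stabilizer forces depth zero, and it then bounds the order of the depth zero parameter. For discrete series of $\GL_n$ these two steps appear in \cite{Bin19}, where they are combined with Plancherel equidistribution.

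The power saving comes from counting representations of $K(1)/K(\fn)$ instead. We bound, uniformly in the place, the sum of the squared dimensions of those which can occur in a representation with small field of rationality (Theorem \ref{thm:local}). An upper bound for their multiplicities in cohomology then finishes the proof. Neither the local Langlands correspondence nor Galois representations are used.

\section{Notations}\label{sec:not}

Algebraic groups are written in bold, and their groups of points over a local field in ordinary type. We write $W$ for the absolute Weyl group of $\bG$ and $\rk$ for its absolute rank, so that $\dim\bG=|\Phi|+\rk$. We fix a closed embedding $\bG\subset\GL_D$ over $k$.

For a finite place $v$, let $F=k_v$, with ring of integers $\cO$, uniformizer $\varpi$, residue field $\Fq$ of characteristic $p$, and $\val(\varpi)=1$. Put $G=\bG(F)$ and
\[
K_v=G\cap\GL_D(\cO),\qquad K_v(n)=G\cap(1+\varpi^nM_D(\cO))\quad(n\ge1).
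\]
For $\fn=\prod\mathfrak p_v^{n_v}$ put $K(\fn)=\prod_{v\mid\fn}K_v(n_v)\prod_{v\nmid\fn}K_v$, and put $K=\prod_vK_v$. The congruence subgroups of any flat affine model of $\bG$ of finite type, in particular those used in \cite{ST14,ST16,Bin19}, arise in this way from a suitable embedding.

We call $v$ \textit{good} if $p>3$, $p\nmid|W|$, $p$ is unramified in $k$, and the closure $\cG$ of $\bG$ in $\GL_{D/\cO}$ is a reductive group scheme. The finitely many other places are \textit{bad}. If $v$ is good, $K_v$ fixes a hyperspecial point $o$ of the building and $K_v(n)$ is the Moy--Prasad group $G_{o,n}$.

The letters $C$ and $c$ denote positive constants, which may change from line to line and depend only on $k$, $\bG$ and the embedding. Thus they never depend on $v$, $n$ or $A$, although they can absorb anything that depends only on a bad place. For example,
\begin{equation}\label{eq:index}
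C^{-1}q^{n\dim\bG}\le[K_v:K_v(n)]\le Cq^{n\dim\bG}.
\end{equation}
This follows from smoothness of $\cG$ at good places and from the exponential map at bad ones. Representations of $p$-adic groups are smooth and complex.

\section{Yu's construction \cite{Yu01}}\label{sec:Yu}

Let $v$ be good and let $\bM$ be a Levi subgroup of $\bG$ over $F$. A generic $\bM$-datum $\Sigma=(\overrightarrow{\bM},y,\overrightarrow r,\overrightarrow\phi,\rho)$ is defined in \cite[Sec. 3]{Yu01}. We need the following features of it.
\begin{enumerate}
\item $\overrightarrow{\bM}=(\bM^0\subsetneq\dots\subsetneq\bM^d=\bM)$ is a tame twisted Levi sequence, and $y$ is a point in the building of $M^0$.
\item $0<r_0<\dots<r_{d-1}\le r_d$ if $d>0$, and $r_0\ge0$ if $d=0$.
\item $\phi_i$ is a character of $M^i$, trivial on $M^i_{y,r_i+}$, and generic if $i<d$. If $r_i>0$ it is nontrivial on $M^i_{y,r_i}$, except that $\phi_d=1$ when $r_{d-1}=r_d$.
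\item $\rho$ is a representation of $M^0_{[y]}$, trivial on $M^0_{y,0+}$, and $\pi_0=\cInd_{M^0_{[y]}}^{M^0}\rho$ is irreducible and supercuspidal.
\end{enumerate}
Put $\phi=\prod_{i=0}^d\phi_i|M^0$. Yu attaches to $\Sigma$ a group $K^d$ and a representation $\kappa$ of it, neither of which depends on $\rho$, and sets $\pi_\Sigma=\cInd_{K^d}^M(\rho\otimes\kappa)$.

\begin{thm}[Yu, Fintzen \cite{Yu01,Fin21a,Fin21b}]\label{thm:Yu}
The representation $\pi_\Sigma$ is irreducible and supercuspidal of depth $r_d$. Every irreducible supercuspidal representation of $M$ is of this form.
\end{thm}

The next result is \cite[Theorems 6.6, 6.7]{HM08}. The hypothesis $C(\overrightarrow{\bM})$ made there holds because $p\nmid|W|$; see \cite[Sec. 3.5]{Kal19}.

\begin{thm}[Hakim--Murnaghan]\label{thm:HM}
If $\pi_\Sigma\cong\pi_{\Sigma'}$, then there is $g\in M$ such that $\bM^0={}^g\bM^{\prime0}$ and $\pi_0\otimes\phi\cong{}^g(\pi_0'\otimes\phi')$.
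\end{thm}

For $\sigma\in\Aut(\C)$ and a representation $\pi$ of any group, let ${}^\sigma\pi=\pi\otimes_{\C,\sigma}\C$. Let $a(\sigma)\in\widehat\Z^\times$ be the cyclotomic character, so that $\sigma(\zeta)=\zeta^{a(\sigma)}$ for every root of unity $\zeta$. Part (a) of the next lemma is the observation used in \cite{Mis15}.

\begin{lem}\label{lem:twist}
\textup{(a)} Let $\chi$ be an unramified character of $M$ and let $\Sigma_\chi$ be obtained from $\Sigma$ by replacing $\rho$ with $\rho\otimes\chi$. Then $\pi_\Sigma\otimes\chi\cong\pi_{\Sigma_\chi}$.

\textup{(b)} For $\sigma\in\Aut(\C)$, the tuple ${}^\sigma\Sigma=(\overrightarrow{\bM},y,\overrightarrow r,{}^\sigma\overrightarrow\phi,{}^\sigma\rho)$ is a generic datum and ${}^\sigma\pi_\Sigma\cong\pi_{{}^\sigma\Sigma}$.
\end{lem}

\begin{proof}
The character $\chi$ is trivial on compact subgroups, so $\chi|K^d$ is inflated from $M^0_{[y]}$ in the same way as $\rho$. This gives (a).

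For (b), suppose that $\phi_i|M^i_{y,r_i}$ is represented by the generic element $X_i$. Then ${}^\sigma\phi_i|M^i_{y,r_i}$ is represented by $a(\sigma)X_i$. As $a(\sigma)$ acts through $\Z_p^\times$, this element is again generic. The representation $\kappa$ is a tensor product of inflations of the $\phi_i$ and of Heisenberg--Weil representations, whose central characters $\hat\phi_i$ are canonical extensions of the $\phi_i$ \cite[Secs. 4, 11]{Yu01}. Multiplying $X_i$ by an element of $\Z_p^\times$ does not change the kernels which define the Heisenberg groups, and so changes neither these groups nor Yu's special isomorphisms. For $p>3$ a finite symplectic group is perfect, so a Heisenberg--Weil representation is determined by its central character. Hence ${}^\sigma\kappa$ is the representation attached to ${}^\sigma\overrightarrow\phi$. Compact induction commutes with $\sigma$, and (b) follows.
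\end{proof}

\begin{lem}\label{lem:order}
Let $\bZ$ be the connected center of $\bM^0$ and suppose that $t=r_d>0$. Then $\phi|Z_{0+}$ has order $p^j$ with $j\ge\max(1,\lfloor t\rfloor)$.
\end{lem}

\begin{proof}
Let $i$ be the least index with $r_i=t$ and put $\bH=\bM^i$, with connected center $\bZ_{\bH}\subset\bZ$. The $\phi_{i'}$ with $i'\ne i$ are trivial on $Z_t$, and $\phi_i$ is nontrivial on $H_{y,t}$. The isogeny $\bZ_{\bH}\times\bH_{\rm sc}\to\bH$ has degree prime to $p$, since $p\nmid|W|$. It therefore induces isomorphisms of Moy--Prasad groups of positive depth. Moreover every character of $H_{\rm sc}$ is trivial on $(H_{\rm sc})_{y,0+}$. For these two facts see \cite[Secs. 3.1, 3.5]{Kal19}. It follows that $\phi_i$ is nontrivial on $(Z_H)_t\subset Z_t$. Thus $\phi$ is nontrivial on $Z_t$, and $j\ge1$.

Since $\bZ$ is tame and $\val(p)=1$, the logarithm shows that $Z_{s+1}=Z_s^p$ for $s\ge1$. So if $t\ge1$, every element of $Z_t$ is a $p^{\lfloor t\rfloor-1}$-th power in $Z_{0+}$. Hence $j\ge\lfloor t\rfloor$.
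\end{proof}

\section{Field of rationality}\label{sec:rat}

\subsection{Stabilizers}

For an irreducible representation $\pi$ of $G$, let $\Gamma(\pi)$ be the group of $\sigma\in\Aut(\C)$ with ${}^\sigma\pi\cong\pi$, and let $\Q(\pi)$ be its fixed field. Call $\pi$ \textit{$A$-rational} if $[\Q(\pi):\Q]\le A$. If $\pi$ is automorphic and ${}^\sigma\pi_f\cong\pi_f$, then ${}^\sigma\pi_v\cong\pi_v$ for every finite $v$. So $\Q(\pi_v)\subset\Q(\pi)$, and the finite components of members of $\cF^{\le A}(\fn)$ are $A$-rational.

\begin{lem}\label{lem:cyc}
Let $\pi$ be $A$-rational. If $a(\sigma)$ takes at most $b$ values modulo $m$ as $\sigma$ runs over $\Gamma(\pi)$, then $m\le2(bA)^2$.
\end{lem}

\begin{proof}
The image of $\Gamma(\pi)$ in $(\Z/m)^\times$ has fixed field $\Q(\pi)\cap\Q(\mu_m)$, so its index is at most $A$. Hence $\sqrt{m/2}\le|(\Z/m)^\times|\le bA$.
\end{proof}

\subsection{Good places}

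\begin{prop}\label{prop:good}
Let $v$ be good and let $\pi$ be $A$-rational of depth $t>0$. Then $p^{\max(1,\lfloor t\rfloor)}\le2(|W|A)^2$.
\end{prop}

\begin{proof}
Let $(M,\omega)$ be the supercuspidal support of $\pi$. By \cite[Theorem 5.2]{MP96}, $\omega$ has depth $t$. By Theorem \ref{thm:Yu}, $\omega=\pi_\Sigma$ for a datum with $r_d=t$.

Let $\sigma\in\Gamma(\pi)$. Unnormalized parabolic induction commutes with $\sigma$, so $(M,{}^\sigma\omega)$ and $(M,\omega)$ are inertially equivalent. Thus ${}^\sigma\omega\cong{}^w\omega\otimes\chi$ for some $w\in N_G(M)$ and some unramified $\chi$. By Lemma \ref{lem:twist}, the data ${}^\sigma\Sigma$ and $({}^w\Sigma)_\chi$ define the same representation of $M$. Theorem \ref{thm:HM} then provides $g\in Mw$, normalizing $\bM^0$, such that
\[
{}^\sigma(\pi_0\otimes\phi)\cong{}^g(\pi_0\otimes\phi)\otimes(\chi|M^0).
\]
Compare central characters on $Z_{0+}$, with $\bZ$ as in Lemma \ref{lem:order}. Neither $\pi_0$ nor $\chi$ contributes. So $\theta=\phi|Z_{0+}$ satisfies
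\[
\theta^{a(\sigma)}={}^g\theta.
\]
Now $\bM^0$ is a twisted Levi subgroup of $\bG$, so $N_G(M^0)/M^0$ is a subquotient of $W$, and $\theta$ has at most $|W|$ conjugates. Hence $a(\sigma)$ takes at most $|W|$ values modulo the order of $\theta$. Lemmas \ref{lem:order} and \ref{lem:cyc} give the result.
\end{proof}

\subsection{Bad places}

Here Yu's data may not be available, and we twist a character of a congruence subgroup instead. The passage away from the nilpotent cone in the next proof is Howe's \cite{How77}. For $\GL_n$, a bound on the level was obtained in \cite[Prop. 1.8]{ST14} from the local Langlands correspondence.

\begin{prop}\label{prop:bad}
Let $v$ be bad and let $\pi$ be $A$-rational. The least $n\ge1$ with $\pi^{K_v(n)}\ne0$ satisfies $q^n\le CA^c$.
\end{prop}

\begin{proof}
We may assume that $n$ is large in terms of $v$. Let $\fg$ be the Lie algebra of $G$ and put $\fg_\cO=\fg\cap M_D(\cO)$. Fix a nondegenerate invariant symmetric bilinear form $\beta$ on $\fg$ and a nontrivial additive character $\psi$ of $F$. Write $\perp$ for duality of lattices under $\psi\circ\beta$, and put $\Lambda=\fg_\cO^\perp$.

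Put $s=\lceil2n/3\rceil$. The exponential map induces a group isomorphism $\varpi^s\fg_\cO/\varpi^n\fg_\cO\cong K_v(s)/K_v(n)$. So $\pi$ contains a character of $K_v(s)$ of the form
\[
\chi_X(\exp Y)=\psi(\beta(X,Y)),\qquad X=\varpi^{-n}X_0,\quad X_0\in\Lambda.
\]

We first keep $X_0$ away from the nilpotent cone. By the Jacobson--Morozov theorem, each nilpotent element of $\Lambda$ has a conjugate in $\varpi\Lambda$. By compactness there are $g_1,\dots,g_h\in G$, depending only on $v$, such that the open set
\[
\mathcal U=\bigcup_i\{Y\in\Lambda:\Ad(g_i)Y\in\varpi\Lambda\}
\]
contains all nilpotent elements of $\Lambda$. As $n$ is large, $g_i^{-1}K_v(n-1)g_i\subset K_v(s)$ for all $i$. If $\Ad(g_i)X_0\in\varpi\Lambda$, then $\chi_X$ is trivial on this subgroup, which contradicts the minimality of $n$. So $X_0$ lies in the compact set $\Lambda\smallsetminus\mathcal U$. Let $f_j$ be the coefficient of the characteristic polynomial on $M_D(F)$ which is homogeneous of degree $j$. The polynomials $f_1,\dots,f_D$ have no common zero on $\Lambda\smallsetminus\mathcal U$. Hence $\val f_j(X_0)\le C$ for some $j$, which we fix.

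Let $\sigma\in\Gamma(\pi)$ and $a=a(\sigma)$. Then $\pi$ also contains ${}^\sigma\chi_X=\chi_{aX}$. Since $\pi$ is irreducible, there is $g\in G$ such that $\chi_X$ and ${}^g\chi_{aX}$ agree on $K_v(s)\cap{}^gK_v(s)$. With $L=\varpi^s\fg_\cO$, this gives
\[
X-\Ad(g)(aX)\in(L\cap\Ad(g)L)^\perp=L^\perp+\Ad(g)L^\perp.
\]
So an element of $X_0+\varpi^{n-s}\Lambda$ is conjugate to an element of $aX_0+\varpi^{n-s}\Lambda$. Applying $f_j$, which is invariant and is Lipschitz on $\Lambda$, we get
\[
\val\big((a^j-1)f_j(X_0)\big)\ge n-s-C.
\]
Therefore $a^j\equiv1\pmod{p^u}$, for an integer $u\ge n/(3\val(p))-C$ which does not depend on $\sigma$. This congruence has at most $2j\le2D$ solutions. Lemma \ref{lem:cyc} gives $p^u\le2(2DA)^2$, and the claim follows.
\end{proof}

\begin{cor}\label{cor:dich}
Let $v$ be any finite place and let $\pi$ be $A$-rational. Then either $v$ is good and $\pi$ has depth zero, or $\pi^{K_v(m)}\ne0$ for some $m\ge1$ with $q^m\le CA^c$.
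\end{cor}

\begin{proof}
For bad $v$ this is Proposition \ref{prop:bad}. Let $v$ be good and let $\pi$ have depth $t>0$. Then $\pi^{G_{x,t+}}\ne0$ for some $x$ in the closure of an alcove at $o$. All absolute roots satisfy $|\alpha(x-o)|\le1$, so $K_v(m)\subset G_{x,t+}$ for $m=\lfloor t\rfloor+2$. Since $m\le3\max(1,\lfloor t\rfloor)$ and $q\le p^{[k:\Q]}$, Proposition \ref{prop:good} gives $q^m\le CA^c$.
\end{proof}

\section{$K$-types}\label{sec:K}

For a finite set $\fB$ of irreducible representations of a compact group, put
\[
\mass(\fB)=\sum_{\tau\in\fB}(\dim\tau)^2.
\]
Let $\fB_v(n,A)$ be the set of irreducible representations of $K_v/K_v(n)$ which occur in some $A$-rational representation of $G$. This section proves the following bound. The trivial bound is $[K_v:K_v(n)]$, which is of order $q^{n(|\Phi|+\rk)}$.

\begin{thm}\label{thm:local}
For every finite place $v$, and all $n\ge1$ and $A\ge1$,
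\[
\mass(\fB_v(n,A))\le CA^cq^{n|\Phi|}.
\]
\end{thm}

Let $\mathbf S$ be a maximal $F$-split torus of $\bG$ and $\mathbf P_0\supset\mathbf S$ a minimal parabolic subgroup. If $v$ is good we choose them to extend to a split torus and a Borel subgroup of $\cG$.

\subsection{Bounded level}

\begin{prop}\label{prop:level}
Let $\fB$ be the set of irreducible representations of $K_v/K_v(n)$ which occur in an irreducible $\pi$ with $\pi^{K_v(m)}\ne0$. Then $\mass(\fB)\le Cq^{2m\dim\bG}q^{n|\Phi|}$.
\end{prop}

\begin{proof}
Let $S^+$ be the set of $s\in S$ with $|\alpha(s)|\ge1$ for all roots $\alpha$ of $\mathbf S$ in $\mathbf P_0$. By the Cartan decomposition, $G=\bigcup_{i,j}K_vg_iS^+g_jK_v$ for a finite family $(g_i)$, which we take to be $\{1\}$ if $v$ is good. Put $P_i={}^{g_i}P_0$.

The matrices in $P_0$ lie in a sum of $\mathbf S$-weight spaces of $M_D(F)$ whose weights are sums of positive roots, the empty sum included. On this sum the operators $\Ad(s^{-1})$, $s\in S^+$, are uniformly bounded. Hence there is an integer $b_v\ge0$ such that
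\[
P_i\cap K_v(m+b_v)\subset{}^{g_isg_j}K_v(m)\qquad\text{for all }i,j,\ s\in S^+,\ m\ge1.
\]
If $v$ is good we can take $b_v=0$, because $M_D(\cO)$ is then the sum of its weight spaces.

Let $\tau\in\fB$ occur in $\pi$. The translates of $\pi^{K_v(m)}$ span $\pi$, so one of them projects nontrivially to $\tau$. Moving it by $K_v$, we may assume that it is the translate by some $g_isg_j$. Then $\tau$ has a nonzero vector fixed by
\[
H_i=(P_i\cap K_v(m+b_v))K_v(n),
\]
and so occurs in $\Ind_{H_i}^{K_v}1$. As in \eqref{eq:index}, $[H_i:K_v(n)]\ge C^{-1}q^{(n-m-b_v)\dim\mathbf P_0}$. Since $\dim\bG-\dim\mathbf P_0\le|\Phi|/2$, we obtain
\[
\sum_{\tau\in\fB}\dim\tau\le\sum_i[K_v:H_i]\le Cq^{m\dim\bG}q^{n|\Phi|/2}.
\]
The mass of $\fB$ is at most the square of this sum.
\end{proof}

\subsection{Level one}

We use the following facts from \cite[Secs. 5--7]{DL76}. Each irreducible representation of $\cG(\Fq)$ occurs in some virtual character $R_T^\theta$. The geometric conjugacy class of $(T,\theta)$ is determined by the representation, and we call it its \textit{series}. The character $\theta$ pulls back to a character of $X_*(T)$ of the same order, and geometric conjugacy means that these pull-backs are $W$-conjugate. One has $|R_T^\theta(1)|=|\cG(\Fq)|_{p'}/|T(\Fq)|\le Cq^{|\Phi|/2}$, and the regular character is
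\begin{equation}\label{eq:reg}
\frac1{|W|}\sum_{w\in W}\sum_\theta R_{T_w}^\theta(1)\,R_{T_w}^\theta .
\end{equation}
Finally, Harish-Chandra induction from a Levi subgroup, along any parabolic subgroup, takes the series of $(T,\theta)$ into the series of $(T,\theta)$ \cite[Prop. 15.7]{CE04}.

\begin{prop}\label{prop:one}
If $v$ is good, then $\mass(\fB_v(1,A))\le CA^cq^{|\Phi|}$.
\end{prop}

\begin{proof}
We first check that two irreducible representations $\tau,\tau'$ of $K_v/K_v(1)=\cG(\Fq)$ contained in an irreducible $\pi$ lie in the same series. This is a form of the association of depth zero types in \cite{MP96}. Let $\mathrm{pr}:\pi\to\tau$ be a $K_v$-equivariant projection. By irreducibility and the Cartan decomposition, $f=\mathrm{pr}\circ\pi(s)|_{\tau'}$ is nonzero for some $s=\lambda(\varpi)$, $\lambda\in X_*(\mathbf S)$. Let $L$ be the centralizer of $\lambda$ in $\cG$. Let $U$ and $\bar U$ be the unipotent groups on which $\lambda$ has positive and negative weights. Then $sU(\cO)s^{-1}$ and $s^{-1}\bar U(\cO)s$ lie in $K_v(1)$. So $f$ induces a nonzero $L(\Fq)$-map $\tau'_{U(\Fq)}\to\tau^{\bar U(\Fq)}$. Hence $\tau$ and $\tau'$ occur in Harish-Chandra inductions of one irreducible representation of $L(\Fq)$, and they lie in the same series.

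Now let $\pi$ be $A$-rational and let $\tau$ occur in $R_T^\theta$. For $\sigma\in\Gamma(\pi)$, the representation ${}^\sigma\tau$ is contained in $\pi$ and occurs in $R_T^{\theta'}$, where $\theta'=\theta^{a(\sigma)}$. So $(T,\theta')$ is geometrically conjugate to $(T,\theta)$. This leaves at most $|W|$ values for $a(\sigma)$ modulo the order of $\theta$. By Lemma \ref{lem:cyc}, that order is at most $m_0=2(|W|A)^2$.

Each $T_w(\Fq)$ is generated by $\rk$ elements, so it has at most $m_0^{\rk+1}$ characters of order at most $m_0$. Project \eqref{eq:reg} to the series of these characters and evaluate at $1$. We get
\[
\mass(\fB_v(1,A))\le\frac1{|W|}\sum_w\ \sum_{\operatorname{ord}\theta\le m_0}R_{T_w}^\theta(1)^2\le Cm_0^{\rk+1}q^{|\Phi|}.\qedhere
\]
\end{proof}

\subsection{Depth zero}

\begin{prop}\label{prop:zero}
Let $v$ be good and $n\ge2$. Let $\fB$ be the set of irreducible representations of $K_v/K_v(n)$ which are nontrivial on $K_v(1)$ and occur in an $A$-rational representation of depth zero. Then $\mass(\fB)\le CA^cq^{n|\Phi|}$.
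\end{prop}

\begin{proof}
We first find fixed vectors. Let $\tau\in\fB$ occur in $\pi$. The spaces $\pi^{G_{y,0+}}$ span $\pi$ as $y$ runs over the building, so $\tau$ has a nonzero vector fixed by $K_v\cap G_{y,0+}$ for some $y$. Conjugating by $K_v$, we may assume that $y$ lies in the apartment of $\mathbf S$ and that $y-o$ is dominant. Let $P=LU$ be the standard parabolic subgroup of $\cG$ for which the roots of $L$ vanish on $y-o$ and those of $U$ are positive on it. Then $K_v\cap G_{y,0+}$ contains $U(\cO)$ and $L(\cO)\cap K_v(1)$. So
\[
\tau^H\ne0,\qquad\text{where }H=U(\cO)\,(L(\cO)\cap K_v(1))\,K_v(n).
\]

Let $Z_q\subset K_v$ be the Teichm\"uller lift of the group of $\Fq$-points of the maximal central torus of $\cG$. It acts on $\pi$ by a character $\chi$ which is fixed by $\Gamma(\pi)$. By Lemma \ref{lem:cyc}, $\chi$ has order at most $2A^2$. So there are at most $CA^c$ possible pairs $(P,\chi)$. Fix one, and let $\fB'$ be the set of irreducible representations $\tau$ of $K_v/K_v(n)$ with $\tau^H\ne0$ on which $Z_q$ acts by $\chi$. It suffices to prove that $\mass(\fB')\le Cq^{n|\Phi|}$.

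Let $\cP$ and $\cP^+$ be the preimages in $K_v$ of $P(\Fq)$ and $U(\Fq)$. Put $\nu=\dim U$. Let $\ell$ and $\ell_L$ be the absolute semisimple ranks of $\cG$ and $L$, and let $\Phi_L$ be the absolute root system of $L$. Put $V=\Ind_H^{\cP^+}1$, which has dimension $q^{(n-1)\nu}$, and let $\fB_1$ be the set of its irreducible constituents. We claim that
\begin{equation}\label{eq:B1}
\mass(\fB_1)\le q^{2(n-1)\nu-(\ell-\ell_L)}.
\end{equation}

To see this, identify $K_v(n-1)/K_v(n)$ with $\operatorname{Lie}\cG(\Fq)$. Its intersection with $H/K_v(n)$ is $\mathfrak p=\operatorname{Lie}P(\Fq)$. Let $\mathfrak m$ be the group of $\Fq$-points of the sum of $\operatorname{Lie}P$ and the root spaces of the negatives of the absolute simple roots outside $\Phi_L$. Then $|\mathfrak m/\mathfrak p|=q^{\ell-\ell_L}$. The group $\cP^+$ acts on $\operatorname{Lie}\cG(\Fq)$ through $U(\Fq)$, and it preserves $\mathfrak p$. It acts trivially on $\mathfrak m/\mathfrak p$, because adding positive roots to the negative of a simple root never gives a negative root.

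Thus $\mathfrak p$ is normal in $\cP^+/K_v(n)$ and acts trivially on $V$. In the quotient of $\cP^+/K_v(n)$ by $\mathfrak p$, the subgroup $\mathfrak m/\mathfrak p$ is central and meets the image of $H$ trivially. So it acts freely on $\cP^+/H$, and its eigenspaces split $V$ into $q^{\ell-\ell_L}$ subrepresentations of equal dimension. Each member of $\fB_1$ therefore has dimension at most $q^{(n-1)\nu-(\ell-\ell_L)}$. Their dimensions add up to at most $\dim V$, and \eqref{eq:B1} follows.

We now return to $K_v$. For $\tau\in\fB'$, let $\tau_1\ne0$ be the sum of the $\cP^+$-isotypic components of $\tau$ belonging to $\fB_1$. Since $\cP=L(\cO)\cP^+$ and $L(\cO)$ normalizes $H$, the space $\tau_1$ is stable under $\cP$. It generates $\tau$, so $\dim\tau\le[K_v:\cP]\dim\tau_1$.

Next consider the part of the regular representation of $K_v/K_v(n)$ on which $Z_q$ acts by $\chi$ and $\cP^+$ acts through members of $\fB_1$. It has dimension $[K_v:Z_q\cP^+]\mass(\fB_1)$, and it contains $\dim\tau$ copies of each $\tau_1$. Therefore
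\[
\mass(\fB')\le[K_v:\cP]\sum_{\tau\in\fB'}\dim\tau\,\dim\tau_1\le[K_v:\cP]\,[K_v:Z_q\cP^+]\,\mass(\fB_1).
\]
Here $[K_v:\cP]\le Cq^\nu$ and $[K_v:Z_q\cP^+]\le Cq^{|\Phi|+\ell-\nu}$. By \eqref{eq:B1}, $\mass(\fB')\le Cq^e$ with
\[
e=|\Phi|+\ell_L+2(n-1)\nu\le|\Phi|+(n-1)(|\Phi_L|+2\nu)=n|\Phi|.
\]
The inequality holds because $\ell_L\le|\Phi_L|$ and $n\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\tau\in\fB_v(n,A)$ occur in the $A$-rational representation $\pi$, and apply Corollary \ref{cor:dich}. The $\tau$ which arise from its second alternative have mass at most $CA^cq^{n|\Phi|}$, by Proposition \ref{prop:level} applied with the largest $m$ allowed there. Those which arise from the first alternative are covered by Proposition \ref{prop:one} if they are trivial on $K_v(1)$, and by Proposition \ref{prop:zero} if they are not.
\end{proof}

\section{Main result}\label{sec:Main}

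Let $G_\infty=\bG(k\otimes\mathbb R)$, with Lie algebra $\fg_\infty$ and a maximal compact subgroup $K_\infty$. Let $A_\infty$ be the identity component of the real points of the maximal $\Q$-split central torus of $\operatorname{Res}_{k/\Q}\bG$. Recall that $\pi$ is \textit{$\xi$-cohomological} if $H^*(\fg_\infty,K_\infty A_\infty;\pi_\infty\otimes\xi)\ne0$. The proof of the following lemma is a standard count of cells.

\begin{lem}\label{lem:mult}
For every irreducible representation $\tau$ of $K/K(\fn)$,
\[
\sum_\pi m(\pi)\dim\Hom_K(\tau,\pi_f)\le C\dim\xi\cdot\dim\tau,
\]
where $\pi$ runs over the $\xi$-cohomological cuspidal representations.
\end{lem}

\begin{proof}
For an open subgroup $J\subset K$ put
\[
Y_J=\bG(k)\backslash\big(G_\infty/K_\infty A_\infty\times\bG(\mathbb A_f)/J\big).
\]
Take $J_0=K(3\cO_k)$ and $J=K(3\fn)$. For $v\mid3$ the group $1+3M_D(\cO)$ is torsion free, so the arithmetic groups $\bG(k)\cap{}^gJ_0$, $g\in\bG(\mathbb A_f)$, are torsion free. Hence $Y_J\to Y_{J_0}$ is a Galois covering with group $J_0/J$.

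By \cite{BS73}, $Y_{J_0}$ is homotopy equivalent to a finite cell complex, say with $b$ cells. So $H^*(Y_J,\xi)$ is the cohomology of a complex of free $\C[J_0/J]$-modules of total rank $b\dim\xi$. It follows that
\[
\dim\Hom_K(\tau,H^*(Y_J,\xi))\le\dim\Hom_{J_0}(\tau,H^*(Y_J,\xi))\le b\dim\xi\cdot\dim\tau.
\]
By \cite{Bor81}, the cuspidal cohomology
\[
\bigoplus_\pi\big(H^*(\fg_\infty,K_\infty A_\infty;\pi_\infty\otimes\xi)\otimes\pi_f^J\big)^{\oplus m(\pi)}
\]
embeds $K$-equivariantly in $H^*(Y_J,\xi)$. This proves the lemma.
\end{proof}

Let $\omega(\fn)$ denote the number of prime ideals dividing $\fn$.

\begin{thm}\label{thm:main}
For all $\xi$, $\fn$ and $A\ge1$,
\[
|\cF^{\le A}(\fn)|\le C\dim\xi\cdot(CA^c)^{\omega(\fn)}\,\Nn^{|\Phi|}.
\]
In particular, $|\cF^{\le A}(\fn)|\ll_{A,\epsilon}\dim\xi\cdot\Nn^{|\Phi|+\epsilon}$ for every $\epsilon>0$.
\end{thm}

\begin{proof}
We have $K/K(\fn)=\prod_{v\mid\fn}K_v/K_v(n_v)$. If $\pi$ belongs to $\cF^{\le A}(\fn)$, each irreducible constituent of $\pi_f^{K(\fn)}$ has the form $\tau=\bigotimes_{v\mid\fn}\tau_v$ with $\tau_v\in\fB_v(n_v,A)$. Summing over such $\tau$ and using Lemma \ref{lem:mult}, we get
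\begin{equation}\label{eq:product}
\begin{aligned}
|\cF^{\le A}(\fn)|&\le\sum_\tau\dim\tau\sum_\pi m(\pi)\dim\Hom_K(\tau,\pi_f)\\
&\le C\dim\xi\prod_{v\mid\fn}\mass(\fB_v(n_v,A)).
\end{aligned}
\end{equation}
Theorem \ref{thm:local} now gives the first assertion. The second follows because $B^{\omega(\fn)}\ll_{B,\epsilon}\Nn^\epsilon$ for every $B\ge1$.
\end{proof}

Now suppose that we are in the setting of \cite{ST14}: the field $k$ is totally real, $G_\infty/A_\infty$ has a compact maximal torus, $\xi$ has regular highest weight, and the $K(\fn)$ are the congruence subgroups of \cite{ST16}. Discrete $\xi$-cohomological representations are then cuspidal. The limit multiplicity theorem (\cite{Shi12}, \cite[Theorem 9.16]{ST16}) gives
\begin{equation}\label{eq:size}
|\cF(\fn)|\asymp_\xi[K:K(\fn)]\qquad\text{as }\Nn\to\infty.
\end{equation}
By \eqref{eq:index}, the right side is $\Nn^{\dim\bG+o(1)}$. In this setting we get the following two results.

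\begin{cor}\label{cor:power}
Let $\fn$ run through any sequence of ideals with $\Nn\to\infty$. Then
\[
|\cF^{\le A}(\fn)|\ll_{A,\xi,\epsilon}|\cF(\fn)|^{1-\frac{\rk}{\dim\bG}+\epsilon}.
\]
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:main} with \eqref{eq:size}, using $|\Phi|=\dim\bG-\rk$.
\end{proof}

\begin{cor}\label{cor:growth}
Let $Q(\fn)$ be the largest norm of a prime power dividing $\fn$. There is $\eta>0$, independent of $\xi$, such that the proportion of $\pi\in\cF(\fn)$ with $[\Q(\pi):\Q]>Q(\fn)^\eta$ tends to $1$ as $\Nn\to\infty$. Here $Q(\fn)=\Nn$ if $\fn$ is a prime power, and $Q(\fn)\gg\log\Nn$ in general.
\end{cor}

\begin{proof}
Write $Q=Q(\fn)$. In \eqref{eq:product}, use Theorem \ref{thm:local} at a place where $q^{n_v}=Q$, and use the trivial bound $[K_v:K_v(n_v)]$ at the other places. By \eqref{eq:index} and \eqref{eq:size},
\[
|\cF^{\le A}(\fn)|/|\cF(\fn)|\ll_\xi A^cQ^{-\rk}.
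\]
Take $A=Q^\eta$ with $c\eta<\rk$. Finally, $\Nn\le Q^{\omega(\fn)}$ and $\omega(\fn)\ll Q/\log Q$ by Chebyshev's bound. So $Q\gg\log\Nn$, and in particular $Q\to\infty$.
\end{proof}

\begin{rem}
The exponent in Theorem \ref{thm:main} does not involve the center of $\bG$, so the theorem also gives a power saving when the central character is fixed. For the unitary groups in $n$ variables treated in \cite{Bin19}, such a family has $\Nn^{n^2-1+o(1)}$ members, and $O(\Nn^{n^2-n+\epsilon})$ of them have bounded degree.
\end{rem}

\begin{rem}\label{rem:sharp}
The exponent in Theorem \ref{thm:local} cannot be lowered for $n=1$. At a good place the Steinberg representation of $G$ has field of rationality $\Q$, and it contains the Steinberg representation of $\cG(\Fq)$, which has dimension $q^{|\Phi|/2}$. For $\mathrm{PGL}_2$ over $\Q$, any smaller exponent in Theorem \ref{thm:main} would give a power saving for newforms on $\Gamma_0(p)$. We do not know how to prove this.
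\end{rem}

\end{document}
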